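\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{thmtools,thm-restate}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Not}[thm]{Notation}
\newtheorem{Con}[thm]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\MC}{Mc}
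\let\phi\varphi

\title{Centralisers of arbitrary subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the centraliser of any subgroup of $\Out(F_n)$ or $\Aut(F_n)$ is of type VF, and so is finitely presented. This was previously known for finite subgroups and for cyclic subgroups. Up to finite index, each centraliser in $\Out(F_n)$ is assembled from two free abelian groups, a product of free groups, and a product of equivariant McCool groups associated to finite groups.
\end{abstract}
\maketitle

\section{Introduction}

If two tuples of elements in a group are simultaneously conjugate, then the conjugating elements form a coset of the centraliser of a subgroup. Centralisers of subgroups are therefore to the simultaneous conjugacy problem what centralisers of elements are to the ordinary one. In this paper we study the centraliser $C(H)$ of an arbitrary subgroup $H$ of $\Out(F_n)$, the outer automorphism group of a free group of rank $n$.

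The finiteness property we aim for is \emph{type VF}. A group has type F when it is the fundamental group of a finite aspherical complex, and type VF when one of its finite index subgroups has type F. This implies finite presentability.

The case where $H$ is trivial is the theorem of Culler and Vogtmann \cite{CV} that $\Out(F_n)$ has type VF. Finite subgroups were treated by Krsti\'c and Vogtmann \cite{KV}, and Bestvina, Feighn and Handel \cite{BFH23} extended this to elements of $C(H)$ which also act trivially on some prescribed subgroups of $F_n$. For an infinite cyclic group $H=\langle\Phi\rangle$, the centraliser is virtually cyclic if $\Phi$ is fully irreducible \cite{BFH97}. It has type VF if $\Phi$ is a Dehn twist, by Rodenhausen and Wade \cite{RW}, and more generally if $\Phi$ grows linearly, by Andrew and Martino \cite{AM}. Very recently, Andrew, Guerch, Horbez and Wade \cite{AGHW} proved that the centraliser of every element of $\Out(F_n)$ or $\Aut(F_n)$ has type VF. They deduce this from a theorem about automorphisms of free-by-cyclic groups.

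The passage from elements to subgroups is not formal. Although $C(H)$ is an intersection of centralisers of elements, finite generation is not inherited by intersections in $\Out(F_n)$, which contains $F_2\times\Z$ for $n\geq 3$. Moreover, the arguments of \cite{AM,AGHW} start from trees determined by the growth of a single automorphism, and the other elements of $H$ have no reason to preserve these. As far as we know, it was open whether $C(H)$ is always finitely generated, even for $H$ generated by two elements.

\subsection*{Results}

We first fix our conventions, which differ from those of \cite{AM} in that maps are written on the left.

\begin{Con}\label{con}
Throughout, $F=F_n$ with $n\geq 2$.
\begin{itemize}
\item A non-abelian free group $G$ is identified with its group of inner automorphisms. Thus $\alpha(g)=\alpha g\alpha^{-1}$ for $\alpha\in\Aut(G)$, and the fixed subgroup $\Fix(S)$ of a subset $S\subseteq\Aut(G)$ is the centraliser of $S$ in $G$.
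\item The trivial group counts as cyclic.
\item If a group $G$ acts on a set containing $x$, then $G_x$ is the stabiliser of $x$.
\end{itemize}
\end{Con}

\begin{defn}\label{def:mccool}
Let $G$ be a non-abelian free group of finite rank, $H$ a subgroup of $\Out(G)$, and $\cL$ a family of subgroups of $\Aut(G)$. The \emph{equivariant McCool group} $\MC(G;\cL;H)$ consists of those $\Psi\in\Out(G)$ which centralise $H$ and which have, for each $L\in\cL$, a representative centralising $L$.

We call it \emph{basic} if $H$ is finite and $\cL$ is a finite family of finitely generated subgroups of $G$.
\end{defn}

For $L\leq G$ the condition says that $\Psi$ acts trivially on $L$, so the basic groups are among those shown to have type VF in \cite{BFH23}. When $\cL$ is empty we obtain $C(H)$. Our main theorem puts no hypothesis on either $H$ or $\cL$.

\begin{restatable}{thm}{centralisers}\label{mainthm}
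Let $H$ be any subgroup of $\Out(F_n)$. Then $C(H)$ is of type VF, and so is $C=\MC(F_n;\cL;H)$ for any family $\cL$ of subgroups of $\Aut(F_n)$.

More precisely, $C$ has a finite index subgroup $C_0$ for which there are short exact sequences
\begin{gather*}
1\longrightarrow C_1\longrightarrow C_0\longrightarrow \Z^k\longrightarrow 1,\\
1\longrightarrow K\longrightarrow C_1\longrightarrow N\longrightarrow 1,\\
1\longrightarrow \Z^m\longrightarrow K\longrightarrow P\longrightarrow 1.
\end{gather*}
Here $N$ has finite index in a finite product of basic equivariant McCool groups, and $P$ has finite index in a finite product of finitely generated free groups.
\end{restatable}

\begin{restatable}{cor}{autcentralisers}\label{autcor}
The centraliser of any subgroup of $\Aut(F_n)$ is of type VF.
\end{restatable}

For cyclic subgroups these statements recover the finiteness results on centralisers in \cite{AM} and \cite{AGHW}, neither of which is used in the proof. We do not consider the full automorphism group of a free-by-cyclic group, which is also treated in \cite{AGHW}.

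\subsection*{Proof Strategy}

We construct a bipartite $F$-tree $T$ which is invariant under both $H$ and $C$ (Proposition~\ref{invarianttree}). On the vertex groups of one kind $C$ acts through a virtually abelian group, and on those of the other kind $H$ acts through a finite group. This is analogous to the tree built in \cite{AGHW} for a free-by-cyclic group, but the construction is different.

We start from $C$, and consider the set $\cA$ of elements of $F$ whose conjugacy classes are fixed by the commutator subgroup of some finite index subgroup of $C$. The following result shows that $\cA$ is large wherever $H$ has interesting dynamics.

\begin{restatable}{prop}{holder}\label{holder}
Let $\xi\in\partial F$ be an attracting fixed point of $\alpha\in\Aut(F)$, and let $Z$ be the group of automorphisms which commute with $\alpha$ and fix $\xi$. Then there is a finitely generated subgroup $B\leq F$, fixed pointwise by $[Z,Z]$, such that $\xi\in\partial B$.
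\end{restatable}

Stabilisers of attracting points were described by Hilion \cite{Hil} for fully irreducible automorphisms, and by Syrigos \cite{Syr} in the relatively irreducible case. Proposition~\ref{holder} needs no assumption on irreducibility or growth. Its proof orders a quotient of $Z$ and applies H\"older's theorem.

Combining this with the subgroup classification of Guirardel and Horbez \cite{GH22}, we show that $H$ virtually preserves a Grushko tree relative to $\cA$ (Proposition~\ref{freesplitting}). We refine that tree using JSJ decompositions, and make it canonical by passing to a tree of cylinders. This last step adapts an idea from \cite{GH21}, where canonical splittings are extracted from invariant free splittings.

Once $T$ is available we follow the plan of Andrew and Martino \cite{AM}: we restrict to vertex groups, and construct preimages as fibre and coset preserving automorphisms of a graph of groups. Their mapping torus is replaced by the full preimage of $H$ in $\Aut(F)$.

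\section{An Illustrative Example}

Let $A$ be a non-abelian free group of finite rank, $G=A*\langle b_1,b_2\rangle$ and $F=G*\langle s\rangle$. For $w\in A$, let $\tau_w$ be the automorphism which is the identity on $G$ and sends $s$ to $sw$. The outer classes of the $\tau_w$ form a subgroup $H\cong A$.

The conjugacy classes fixed by all of $H$ are those meeting $G$. Indeed, in a cyclically reduced word involving $s$, a suitable $\tau_w$ makes one of the subwords between consecutive letters $s^{\pm1}$ as long as we please. So each element of $C(H)$ has a representative $\psi$ with $\psi(G)=G$, and then $\psi(s)=us^{\pm1}v$ with $u,v\in G$. The automorphisms $\psi\tau_w\psi^{-1}$ and $\tau_w$ are in the same outer class and agree on $G$, so they are equal. Evaluating $\psi\tau_w=\tau_w\psi$ at $s$ shows that the exponent of $s$ is $+1$ and that $\psi(w)=v^{-1}wv$. After composing with an inner automorphism we have
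\[
\psi(G)=G,\qquad \psi|_A=\mathrm{id},\qquad \psi(s)\in Gs.
\]
Conversely, every such automorphism commutes with every $\tau_w$. We obtain an exact sequence
\[
1\longrightarrow G\longrightarrow C(H)\longrightarrow \MC(G;\{A\};1)\longrightarrow 1.
\]

Both $H$ and $C(H)$ preserve the splitting of $F$ with two vertices, labelled $A$ and $G$, joined by two edges, labelled $A$ and $1$. The group $C(H)$ acts trivially on $A$, while $H$ acts trivially on $G$. The kernel above consists of twists about the trivial edge, and plays the role of $P$ in Theorem~\ref{mainthm}. Notice that $C(H)$ has infinite index in the centraliser of each non-trivial $\Phi\in H$, since it contains no non-trivial power of $\Phi$.

Now let $\iota$ interchange $b_1$ and $b_2$ and fix $A$ and $s$, and let $H'=H\times\langle\iota\rangle$. The outer class of $\psi$ as above centralises $H'$ exactly when $\psi$ commutes with $\iota$, and the sequence becomes
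\[
1\longrightarrow A\longrightarrow C(H')\longrightarrow \MC(G;\{A\};\langle\iota\rangle)\longrightarrow 1.
\]
So $C(H')$ has infinite index in $C(H)$, although $H$ has index two in $H'$. As with the roots considered in \cite{AM}, we may not simply replace $H$ by a finite index subgroup.

\section{Preliminaries}

In this section $G$ is a non-abelian free group of finite rank.

\subsection*{Subgroups and Fixed Subgroups}

We use the following standard facts without comment. Roots in $G$ are unique. If $A,B\leq G$ are finitely generated then so is $A\cap B$, we have $\partial(A\cap B)=\partial A\cap\partial B$, and there are only finitely many double cosets $AxB$ with $A\cap xBx^{-1}\neq1$. In particular, a conjugacy class of $G$ meets $A$ in finitely many conjugacy classes of $A$. The group $\Out(G)$ is virtually torsion free.

\begin{thm}[\cite{BH,MV}; see also \cite{GL15}]\label{fixed}
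For every $S\subseteq\Aut(G)$ the subgroup $\Fix(S)$ is finitely generated, and equals $\Fix(S_0)$ for some finite $S_0\subseteq S$.
\end{thm}

\begin{thm}[\cite{BFH04}]\label{solvable}
Solvable subgroups of $\Out(G)$ are finitely generated and virtually abelian.
\end{thm}

\subsection*{Dynamics on the Boundary}

Fix a basis of $G$. For $\xi\in\partial G$, let $U_i$ be the set of boundary points having the same first $i$ letters as $\xi$. If $\alpha\in\Aut(G)$ fixes $\xi$, we say that $\xi$ is
\begin{itemize}
\item \emph{singular} if $\xi\in\partial\Fix(\alpha)$;
\item \emph{attracting} if, for each $c$, we have $\alpha(U_i)\subseteq U_{i+c}$ for all large $i$;
\item \emph{repelling} if it is attracting for $\alpha^{-1}$.
\end{itemize}
In the singular case $\alpha$ moves the prefixes of $\xi$ a bounded distance, so by bounded cancellation there is $c$ with $\alpha^{\pm1}(U_{i+c})\subseteq U_i$ for all $i$.

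\begin{thm}[\cite{GJLL}]\label{gjll}
Each fixed point of $\alpha$ in $\partial G$ is of exactly one of these three types. There are finitely many $\Fix(\alpha)$-orbits of attracting fixed points.
\end{thm}

\begin{thm}[\cite{LL}]\label{ll}
For each $\alpha\in\Aut(G)$ there is $q\geq1$ such that $\alpha^{qj}(\eta)$ converges as $j\to\infty$, for every $\eta\in\partial G$. In particular, every non-empty closed $\alpha$-invariant subset of $\partial G$ contains a periodic point.
\end{thm}

\subsection*{Free Factor Systems}

A \emph{free splitting} of $G$ is a minimal simplicial $G$-tree, possibly a point, with trivial edge stabilisers. The conjugacy classes of its non-trivial vertex stabilisers form a \emph{free factor system} $\cF$, which is \emph{proper} if the tree is not a point. We refer to these stabilisers as the \emph{members} of $\cF$, and say that $\cF$ \emph{carries} an element if that element is elliptic. Chains of free factor systems have bounded length, and each subset of $G$ is carried by a unique smallest system \cite[Section 2.6]{BFH00}.

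A proper system is \emph{sporadic} if it comes from a splitting with one orbit of edges. That splitting is then invariant under every automorphism preserving $\cF$. An outer automorphism preserving $\cF$ is \emph{fully irreducible relative to $\cF$} if none of its positive powers preserves a strictly larger proper system.

\begin{thm}[{\cite[Theorem 1]{GH22}}]\label{gh}
Let $\cF$ be a proper non-sporadic free factor system, and let $H\leq\Out(G)$ be any subgroup preserving each conjugacy class in $\cF$. Then either $H$ virtually preserves a strictly larger proper free factor system, or $H$ contains an element which is fully irreducible relative to $\cF$.
\end{thm}

We also need a well known consequence of train track theory.

\begin{lem}\label{traintrack}
Let $\Phi\in\Out(G)$. Suppose either that $\Phi$ is fully irreducible relative to a proper non-sporadic system $\cF$, or that $\Phi$ grows exponentially and $\cF$ is empty. Then some power of $\Phi$ has a representative with at least three periodic points in $\partial G$, one of which is an attracting fixed point lying in the boundary of no member of $\cF$.
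\end{lem}
\begin{proof}
Represent a power of $\Phi$ by an improved relative train track map $f$ in which $\cF$ is realised by a filtration element \cite[Theorem 5.1.5]{BFH00}. Some stratum above this filtration element grows exponentially. This is clear in the second case. In the first case the top stratum would otherwise be a single edge, whose complement would define an invariant sporadic system larger than $\cF$.

After iterating $f$, some edge $e$ of this stratum has image $peq$, where both $p$ and $q$ cross the stratum. Lift $f$ so that $\tilde f(\tilde e)=\tilde p\tilde e\tilde q$, and let $\alpha$ be the corresponding automorphism. Edges of the stratum do not cancel when the iterates of $e$ are tightened \cite[Lemma 5.8]{BH}. So the tightened paths $\tilde f^j(\tilde e)$ are nested, and their union is a line whose ends $\xi,\xi'$ are fixed by $\alpha$. Both ends cross the stratum infinitely often, so neither is in the boundary of a member of $\cF$.

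The terminal points $x_j$ of these paths move along the line towards $\xi$, with $\tilde f(x_j)=x_{j+1}$ and $d(x_j,x_{j+1})\to\infty$. Hence $\xi$ is neither singular nor repelling, so it is attracting. The same holds for $\xi'$. Applying Theorem~\ref{ll} to $\alpha^{-1}$ and any point other than $\xi,\xi'$ gives a third periodic point.
\end{proof}

\subsection*{Actions on Trees}

Trees are simplicial and actions are without inversions, unless we say otherwise. Recall that a group all of whose elements are elliptic fixes a vertex or an end, and that it fixes a vertex if it is finitely generated.

\begin{lem}[compare {\cite[Section 1]{Bow}}]\label{ends}
Let $G$ act cocompactly on a tree $Y$ with cyclic edge stabilisers, and fix a vertex $y_0$. For each end $\omega$ of $Y$ there is a point $\hat\omega\in\partial G$ such that $g_j\to\hat\omega$ whenever $g_jy_0\to\omega$. This point lies in $\partial G_y$ for no vertex $y$.
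\end{lem}
\begin{proof}
Extend $g\mapsto gy_0$ to an equivariant map $p$ from the Cayley tree to $Y$, linear on edges. For an edge $e$ of $Y$, let $K_e$ be the convex hull of the preimage of its midpoint. Then $G_e$ acts cocompactly on $K_e$. Hence the family $(K_e)$ is locally finite, and $p(K_e)$ lies uniformly close to $e$.

Let $e_1,e_2,\dots$ be the ray from $y_0$ to $\omega$, and let $k_i$ be the point of $K_{e_i}$ nearest to $1$, so that $d(1,k_i)\to\infty$. If $gy_0$ lies beyond $e_i$ then $[1,g]$ passes through $k_i$. So the $k_i$ lie on a ray, and its endpoint $\hat\omega$ has the first property. This ray has unbounded image in $Y$, whereas a ray to a point of $\partial G_y$ has bounded image.
\end{proof}

In particular, if an automorphism of $G$ acts compatibly on $Y$ and fixes $\omega$, then it fixes $\hat\omega$.

Our next lemma is a version of the usual description of groups of twists, as in \cite{Lev}. Let $G$ act on a tree $Y$ whose edges are oriented invariantly. A \emph{family} is a collection $\chi=(\chi_v)$ of automorphisms of $G$, indexed by the vertices and all in the same outer class, with $\chi_{gv}=g\chi_vg^{-1}$ for $g\in G$. Families are multiplied vertex by vertex. For an edge $e$ from $v$ to $w$, put $z_e(\chi)=\chi_v^{-1}\chi_w\in G$.

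\begin{lem}\label{twists}
Let $\cK$ be a group of families. Suppose that $\chi'_v$ commutes with $z_e(\chi)$ whenever $\chi,\chi'\in\cK$ and $e$ starts at $v$. Then $\chi\mapsto(z_e(\chi))_e$, where $e$ ranges over representatives of the edge orbits, is an injective homomorphism on $\cK$.
\end{lem}
\begin{proof}
We have $z_e(\chi\chi')=(\chi'_v)^{-1}z_e(\chi)\chi'_w=z_e(\chi)z_e(\chi')$. If every $z_e(\chi)$ is trivial then $\chi_v$ is independent of $v$. It then commutes with $G$, and so is the identity.
\end{proof}

We use the canonical cyclic JSJ tree of Guirardel and Levitt, relative to a possibly infinite set of elements.

\begin{thm}[{\cite[Theorems 9.5 and 9.18]{GL17}}]\label{jsj}
Let $\cB$ be a conjugation invariant subset of $G$ which is carried by no proper free factor system. There is a cocompact $G$-tree $J$, canonically associated to the pair $(G,\cB)$, in which edge stabilisers are infinite cyclic and the elements of $\cB$ are elliptic. Each edge joins a vertex with cyclic stabiliser to a vertex with non-abelian stabiliser.

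Call a vertex $x$ with non-abelian stabiliser \emph{rigid} if $G_x$ is elliptic in every cyclic splitting of $G$ relative to $\cB$. If it is not rigid then it is a \emph{surface vertex}, meaning that $G_x$ is the fundamental group of a compact surface and:
\begin{itemize}
\item the edges at $x$ have distinct boundary subgroups as their stabilisers;
\item each element of $\cB\cap G_x$ lies in a boundary subgroup;
\item each boundary subgroup fixes an edge at $x$ or contains a non-trivial element of $\cB$.
\end{itemize}
\end{thm}

Rigid vertices will be handled by the following form of Paulin's argument \cite{Pau}.

\begin{lem}\label{paulin}
Let $\cB\subseteq G$, and suppose that $G$ has no non-trivial splitting over a cyclic subgroup in which all elements of $\cB$ are elliptic. Then there is a finite $\cB_0\subseteq\cB$ such that only finitely many elements of $\Out(G)$ fix the conjugacy class of each element of $\cB_0$.
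\end{lem}
\begin{proof}
The closure of projectivised Outer space is compact \cite{CM}, and its points are very small actions on $\R$-trees \cite{CL}. In such a tree every non-trivial elliptic element fixes a branch point. There are finitely many orbits of branch points, and their stabilisers are finitely generated \cite{GaL}. By the relative Rips theorem \cite[Theorem 9.6]{BF}, $G$ splits non-trivially over a cyclic subgroup relative to these stabilisers. So there is no such tree in which all elements of $\cB$ are elliptic.

By compactness the same is true of a finite subset $\cB_0$. If infinitely many outer automorphisms fixed the classes of $\cB_0$, then the translates of a point of Outer space under them would accumulate, after rescaling, on a tree in which all elements of $\cB_0$ are elliptic.
\end{proof}

\subsection*{Equivariant McCool Groups}

\begin{thm}[{\cite[Theorem 1.2 and Section 2]{BFH23}}]\label{mccool}
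Basic equivariant McCool groups are of type VF.
\end{thm}

\begin{lem}\label{finiteorbit}
Let $W\leq\Aut(G)$ contain $G$ with finite index. Let $Q\leq W$, and let $Q_0\leq Q\cap G$ be normal and of finite index in $Q$. Then $\MC(G;\{Q\};W/G)$ has finite index in $\MC(G;\{Q_0\};W/G)$.
\end{lem}
\begin{proof}
The larger group acts by conjugation on the $G$-conjugacy classes of homomorphisms $Q\to W$, and the smaller group is the stabiliser of the inclusion. We show that the orbit of the inclusion is finite. If $Q_0=1$, this holds because $W$ is finitely generated and virtually free, and so has finitely many $G$-conjugacy classes of finite subgroups.

Otherwise the centraliser $Z$ of $Q_0$ in $G$ is infinite cyclic. Given an element of the larger group, choose a representative $\psi$ centralising $Q_0$. Then $c(q)=\psi q\psi^{-1}q^{-1}$ lies in $Z$ for all $q\in Q$, and $c$ descends to a cocycle on $Q/Q_0$. Cohomologous cocycles give $Z$-conjugate homomorphisms $q\mapsto c(q)q$, and $H^1(Q/Q_0;Z)$ is finite.
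\end{proof}

\section{Proof of the theorem}

\subsection*{Notation and Attracting Points}

\begin{Not}\label{notation}
We fix $H$ and $\cL$, and put $C=\MC(F;\cL;H)$.
\begin{itemize}
\item Enlarging $H$ to contain the image of each $L\in\cL$ does not change $C$, so we assume that it does contain them.
\item $E$ and $\hC$ are the full preimages of $H$ and $C$ in $\Aut(F)$. Since $[\hC,E]\leq F$, the product $\Gamma=\hC E$ is a group, in which both factors are normal.
\item An element of $E$ is \emph{$C$-periodic} if its $\hC$-conjugacy class is a finite union of $F$-conjugacy classes. It is \emph{tame} if it has a positive power which is $C$-periodic.
\item $\cA$ is the set of $g\in F$ whose conjugacy class is fixed by $[C',C']$ for some finite index subgroup $C'\leq C$, which may depend on $g$.
\end{itemize}
\end{Not}

The set $\cA$ is $\Gamma$-invariant, is closed under powers and roots, and contains all $C$-periodic elements of $F$. Every element of every $L\in\cL$ is $C$-periodic. The next lemma gives two further sources of tame elements; the first is a variant of the finiteness of principal automorphisms up to isogredience \cite{FH}.

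\begin{lem}\label{tame}
An element $\alpha\in E$ is tame if either
\begin{enumerate}[(i)]
\item it has at least three periodic points in $\partial F$, or
\item it fixes an edge of a free splitting of $F$ on which $\langle F,\alpha\rangle$ acts.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Replace $\alpha$ by a power with three fixed points. Its $\hC$-conjugates also have three fixed points, and have the form $u\alpha$ with $u\in F$. The map $x\mapsto u\alpha(x)$ is a quasi-isometry of $F$ with constants independent of $u$, and induces $u\alpha$ on $\partial F$. It therefore moves the median $x$ of three fixed points a uniformly bounded distance. So $x^{-1}(u\alpha)x=(x^{-1}u\alpha(x))\alpha$ is one of finitely many automorphisms.

(ii) The two sides of the edge determine a partition $\partial F=V\sqcup V'$ into non-empty $\alpha$-invariant clopen sets. By Theorem~\ref{ll} there are periodic points $\xi\in V$ and $\xi'\in V'$. By (i) it is enough to find a third, so suppose there is none.

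After passing to a power, every point of $V$ converges to $\xi$ under both forward and backward iteration. So $\xi$ is singular, and there is a non-trivial $g\in\Fix(\alpha)$, whose fixed points must be $\xi$ and $\xi'$. The north--south dynamics of $g$ give $gV\neq V$. The symmetric difference of $V$ and $gV$ is thus a non-empty closed invariant set missing $\xi$ and $\xi'$, which contradicts Theorem~\ref{ll}.
\end{proof}

\begin{lem}\label{twistor}
Let $\alpha\in E$ and $u\in\Fix(\alpha)$. If $\alpha$ and $\alpha u$ are both tame then $u\in\cA$.
\end{lem}
\begin{proof}
We may assume that $u\neq1$. Since $(\alpha u)^q=\alpha^qu^q$, we may also assume that $\alpha$ and $\beta=\alpha u$ are $C$-periodic. Let $\alpha_i$ and $\beta_j$ represent the finitely many $F$-conjugacy classes of their $\hC$-conjugates. Each $\hC$-conjugate of the pair $(\alpha,\beta)$ is $F$-conjugate to some $(\alpha_i,x\beta_jx^{-1})$ with $x\in F$ and $\Fix(\alpha_i)\cap x\Fix(\beta_j)x^{-1}\neq1$. There are finitely many possibilities for the double coset $\Fix(\alpha_i)x\Fix(\beta_j)$, and it determines the $F$-conjugacy class of the pair. Hence $u=\alpha^{-1}\beta$ is $C$-periodic.
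\end{proof}

We now prove the result on attracting points stated in the introduction.

\holder*

\begin{proof}
Let $Z_0$ and $Z_+$ consist of the elements of $Z$ for which $\xi$ is singular and attracting, respectively. By Theorem~\ref{gjll}, $Z=Z_+\sqcup Z_0\sqcup Z_+^{-1}$.

The set $Z_0$ is a normal subgroup, because $\partial\Fix(\beta)\cap\partial\Fix(\gamma)\subseteq\partial\Fix(\beta\gamma)$ and $\gamma(\partial\Fix(\beta))=\partial\Fix(\gamma\beta\gamma^{-1})$. The description in terms of the sets $U_i$ shows that $Z_+$ contains $Z_+Z_+$, $Z_0Z_+$ and $Z_+Z_0$. A $Z$-conjugate of an element of $Z_+$ is not in $Z_0$, and attracts a neighbourhood of $\xi$, so it lies in $Z_+$. Therefore $Z/Z_0$ has a bi-invariant total order whose positive cone is the image of $Z_+$.

We claim that if $\beta\in Z_+$ commutes with $\gamma\in Z$, then $\gamma\leq\beta^r$ for some $r\geq 1$. Take $U=U_i$ with $i$ large, so that the neighbourhoods $\beta^j(U)$ of $\xi$ are nested and shrink to $\xi$. Since $\gamma(U)$ is a neighbourhood of $\xi$, there is $r$ with $\beta^r(U)\subseteq\gamma(U)$. Then $\delta=\gamma^{-1}\beta^r$ maps $U$ into itself. As $\delta$ commutes with $\beta$, it maps each $\beta^j(U)$ into itself.

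If $\xi$ were repelling for $\delta$, then for large $j$ the sets $\delta^{-l}(\beta^j(U))$ would shrink to $\xi$ as $l\to\infty$. But they all contain the infinite set $\beta^j(U)$. So $\delta\in Z_0\cup Z_+$, which proves the claim.

Now take any $\beta\in Z_+$ and $\gamma\in Z$. Since $\alpha$ is central in $Z$ and lies in $Z_+$, the claim gives $\gamma\leq\alpha^r$ and $\alpha\leq\beta^{r'}$ for some $r,r'\geq1$. Thus $\gamma\leq\beta^{rr'}$, and the order is Archimedean. By H\"older's theorem $Z/Z_0$ is abelian, that is, $[Z,Z]\leq Z_0$.

Put $B=\Fix(Z_0)$. By Theorem~\ref{fixed}, $B$ is the intersection of finitely many finitely generated groups $\Fix(\beta)$ with $\beta\in Z_0$. Each of these has $\xi$ in its boundary, so $B$ does too.
\end{proof}

\begin{lem}\label{carried}
Let $\alpha\in E$ be tame, and let $\xi\in\partial F$ be a fixed point of $\alpha$ which is not singular. Then $\xi\in\partial B$ for some finitely generated subgroup $B$ contained in $\cA$.
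\end{lem}
\begin{proof}
Replacing $\alpha$ by a positive or negative power, we may assume that it is $C$-periodic and that $\xi$ is attracting. By Theorem~\ref{gjll}, the $\hC$-orbit of the pair $(\alpha,\xi)$ is a finite union of $F$-orbits. So, with $Z$ and $B$ as in Proposition~\ref{holder}, the image $C'$ of $Z\cap\hC$ has finite index in $C$. Every element of $[C',C']$ has a representative in $[Z,Z]$, and this fixes $B$ pointwise.
\end{proof}

The last two lemmas combine to give a fixed point property, which we will use three times.

\begin{prop}\label{elliptic}
Let $G\leq F$ be finitely generated and non-abelian, and let $M\leq E$ contain $G$ as a normal subgroup. Suppose that $M$ acts on a tree $Y$ so that the $G$-action is cocompact, with cyclic edge stabilisers and non-trivial vertex stabilisers, and so that every element of $\cA\cap G$ is elliptic. Then every subgroup $\Sigma\leq M$ consisting of tame elements fixes a vertex of $Y$.
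\end{prop}
\begin{proof}
First, if $\alpha\in\Sigma$ fixes an end $\omega$ of $Y$, then $\hat\omega$ is singular for $\alpha$. For otherwise Lemma~\ref{carried} gives $\hat\omega\in\partial(B\cap G)$, where $B\cap G$ is finitely generated and contained in $\cA$. Such a group fixes a vertex, contrary to Lemma~\ref{ends}.

Suppose that some $\alpha\in\Sigma$ is hyperbolic, and apply this to an end of its axis. By Lemma~\ref{ends} the finitely generated group $\Fix(\alpha)\cap G$ fixes no vertex, so it contains a hyperbolic element $g$. As $g$ commutes with $\alpha$ they have the same axis, and there are $r\geq1$ and $l\neq0$ such that $\alpha^rg^l$ fixes a vertex $y$. Then $\alpha^rg^l$ has a periodic point in $\partial G_y$. It also fixes the two points $g^{\pm\infty}$, which are not in $\partial G_y$, so it is tame by Lemma~\ref{tame}. Lemma~\ref{twistor} now gives $g^l\in\cA$, which is impossible as $g$ is hyperbolic.

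So every element of $\Sigma$ is elliptic, and we may assume that $\Sigma$ fixes an end $\omega$. By the first paragraph and Theorem~\ref{fixed}, $\hat\omega\in\partial(\Fix(\Sigma)\cap G)$. Hence $\Sigma$ commutes with a hyperbolic element of $G$. It then acts on the axis of that element by translations, all of which are trivial.
\end{proof}

\subsection*{A Virtually Invariant Free Splitting}

Let $\cF$ be the smallest free factor system carrying $\cA$. It is $\Gamma$-invariant, and we refer to its members simply as \emph{factors}.

Call a free splitting $S$ of $F$ \emph{periodic} if the action extends to the preimage $E'$ of a finite index subgroup $H'\leq H$. We are free to make $H'$ smaller, and we always assume that $E'$ preserves each $F$-orbit of oriented edges. Each edge stabiliser $E'_e$ then maps isomorphically onto $H'$, and consists of tame elements by Lemma~\ref{tame}.

\begin{prop}\label{freesplitting}
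There is a periodic free splitting $S$ whose non-trivial vertex stabilisers in $F$ are exactly the factors.
\end{prop}
\begin{proof}
Among the periodic free splittings in which all elements of $\cA$ are elliptic, choose $S$ with minimal free factor system. (The trivial splitting is one candidate.) Suppose that $G=F_v$ is a non-trivial vertex stabiliser which is not a factor. Then $\cA\cap G$ is carried by a proper free factor system of $G$ which is invariant under $E'_v$, namely the one induced by $\cF$.

After shrinking $H'$, we will find an $E'_v$-tree $Y$ which is a non-trivial free splitting of $G$, in which the elements of $\cA\cap G$ and the groups $E'_e$, for $e$ incident to $v$, are all elliptic. Blowing up the orbit of $v$ into copies of $Y$ and passing to the minimal subtree then contradicts the choice of $S$.

Suppose that $G$ is cyclic, so that $\cA\cap G=\{1\}$. We may assume that $E'_v$ centralises $G$. If two edges at $v$ had different stabilisers, these would contain tame elements $\alpha$ and $\alpha u$ with $1\neq u\in G$, contradicting Lemma~\ref{twistor}. So all edges at $v$ have the same stabiliser $\Sigma$, and $E'_v=G\times\Sigma$. We let $Y$ be a line on which $G$ acts by translations and $\Sigma$ acts trivially.

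Suppose that $G$ is non-abelian. Choose $\cF'$ maximal among the proper free factor systems of $G$ which carry $\cA\cap G$ and have finite orbit under $E'_v$. We may assume that $E'_v$ preserves each conjugacy class in $\cF'$.

If $\cF'$ were non-sporadic, Theorem~\ref{gh} and Lemma~\ref{traintrack} would give $\alpha\in E'_v$ with three periodic points, including a non-singular fixed point $\xi\in\partial G$ in the boundary of no member of $\cF'$. By Lemmas~\ref{tame} and~\ref{carried}, $\xi$ would lie in the boundary of a finitely generated subgroup contained in $\cA\cap G$. But such a subgroup lies in a member of $\cF'$.

So $\cF'$ is sporadic, and we let $Y$ be the corresponding splitting with one orbit of edges. The group $E'_v$ acts on $Y$, and we may assume that it has no inversions. Each $E'_e$ is elliptic by Proposition~\ref{elliptic}.
\end{proof}

If $\cA=\{1\}$ then $F$ acts freely on $S$, so $H$ is finite. Each $L\in\cL$ meets $F$ trivially, and so is a finite subgroup of the virtually free group $E$. There are finitely many $F$-conjugacy classes of these, so by Lemma~\ref{finiteorbit} the group $C$ has finite index in the basic group $\MC(F;\emptyset;H)$. In this case Theorem~\ref{mainthm} follows from Theorem~\ref{mccool}.

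From now on we assume that $\cA\neq\{1\}$. By repeatedly collapsing the orbit of an edge which joins a vertex with trivial $F$-stabiliser to a vertex in another orbit, we arrange that every vertex stabiliser $F_v$ of $S$ is a factor.

\subsection*{The Invariant Tree}

For each non-abelian factor $G$, let $J_G$ be the tree given by Theorem~\ref{jsj} for the set $\cA\cap G$; the theorem applies by minimality of $\cF$. For a cyclic factor let $J_G$ be a point. The group $\Gamma$ acts on the disjoint union of these trees, with finitely many $F$-orbits of edges. So the edge groups consist of $C$-periodic elements, and lie in $\cA$.

It follows that, for a surface vertex $y$, the set $\cA\cap F_y$ is exactly the union of the boundary subgroups. Any subgroup contained in this set lies in a single boundary subgroup. Indeed, a finitely generated one has only finitely many conjugacy classes of maximal cyclic subgroups, and so is cyclic.

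We modify $J_G$ in two steps. First, for each surface vertex $y$ and each boundary subgroup of $F_y$ which fixes no edge at $y$, we attach an edge from $y$ to a new terminal vertex, both stabilised by that subgroup. The edges at $y$ now correspond bijectively to the boundary subgroups. Second, we collapse every edge which does not meet a surface vertex. Call the result $Y_G$, and let $V_0$ be the set of all vertices of all the trees $Y_G$, other than the surface vertices. The construction is $\Gamma$-equivariant.

\begin{prop}\label{vertexgroups}
The following hold.
\begin{enumerate}[(i)]
\item The groups $F_X$, for $X\in V_0$, are non-trivial and finitely generated, and $F_X\cap F_{X'}=1$ if $X\neq X'$. Each non-trivial subgroup contained in $\cA$ lies in one of them.
\item For $X\in V_0$, the image of $\hC_X$ in $\Out(F_X)$ is finitely generated and virtually abelian.
\item For a surface vertex $y$, the image of $E_y$ in $\Out(F_y)$ is finite.
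\end{enumerate}
\end{prop}
\begin{proof}
(i) The $F_X$ are vertex groups in cocompact cyclic splittings of the factors, so are finitely generated, and they are non-trivial by construction. Distinct factors intersect trivially. A segment between two elements of $V_0$ in the same $Y_G$ contains two edges at a surface vertex, and distinct boundary subgroups intersect trivially.

A finitely generated subgroup contained in $\cA$ lies in a factor $G$ and fixes a vertex of $Y_G$. If this is a surface vertex then the subgroup lies in a boundary subgroup, and fixes an adjacent vertex. The general case follows because the $F_X$ intersect trivially.

(ii) Let $x$ be a rigid vertex of $J_G$. Since the edge groups lie in $\cA$, any cyclic splitting of $F_x$ relative to $\cA\cap F_x$ could be used to refine $J_G$, so there is no non-trivial one. Lemma~\ref{paulin} provides a finite set $\cB_0\subseteq\cA\cap F_x$.

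Choose $C'$ of finite index in $C$, preserving the $F$-orbit of $x$, such that $[C',C']$ fixes the $F$-conjugacy class of each element of $\cB_0$. Each of these classes meets $F_x$ in finitely many classes, so $[C',C']$ has finite image in $\Out(F_x)$. As $\Out(F_x)$ is virtually torsion free, the image of $C'$ is virtually abelian.

Now let $X\in V_0$; we may assume that $F_X$ is non-abelian. Let $J_X$ be the subtree which was collapsed to $X$. Its vertices are rigid or have cyclic stabiliser. By the above, there is a finite index subgroup $C'\leq C$, preserving the $F$-orbit of each vertex $x$ of $J_X$, whose image in each $\Out(F_x)$ is abelian. So each element of $\Out(F_X)$ in the image of $[C',C']$ is the outer class of a family $(\chi_x)$ on $J_X$ in which $\chi_x$ centralises $F_x$.

For such a family, $z_e(\chi)$ lies in the centraliser of $F_e$, which is cyclic. An automorphism centralising $F_e$ centralises this cyclic group too. By Lemma~\ref{twists} these families form an abelian group. Thus the image of $C'$ in $\Out(F_X)$ is metabelian, and Theorem~\ref{solvable} applies.

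(iii) The group $\Gamma_y$ permutes the boundary subgroups, so it acts on the surface by mapping classes. The images of $E_y$ and $\hC_y$ commute. If the first is infinite, it contains an element $\Phi$ of infinite order.

If $\Phi$ is reducible, then its canonical reduction system is a non-empty finite set of non-peripheral curves, preserved by $\hC_y$ (see \cite{BLM}, and \cite{Wu} for non-orientable surfaces). These curves give $C$-periodic elements of $F_y$ outside the boundary subgroups, which is impossible.

If $\Phi$ is pseudo-Anosov then it grows exponentially. By Lemmas~\ref{traintrack} and~\ref{tame}, some tame $\alpha\in E_y$ has a non-singular fixed point $\xi\in\partial F_y$. By Lemma~\ref{carried}, $\xi$ lies in the boundary of a finitely generated subgroup contained in $\cA\cap F_y$. So $\xi=g^{\infty}$ for a generator $g$ of a boundary subgroup. But then $\alpha(g)=g$, and $\xi$ is singular after all.
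\end{proof}

\begin{Not}
Fix a finite index normal subgroup $H^1\leq H$, with preimage $E^1$, such that $E^1$ acts on $S$ preserving each $F$-orbit of oriented edges, and such that $H^1$ acts trivially on $F_y$ for every surface vertex $y$. This is possible by Proposition~\ref{vertexgroups}(iii).

A \emph{section} is a subgroup $\Sigma\leq E^1$ which maps isomorphically onto $H^1$. The group $\Gamma$ permutes the sections by conjugation. Let $V_1$ be the set of sections which fix at least two elements of $V_0$. Let $T$ be the bipartite graph with vertex set $V_0\sqcup V_1$ which has an edge $(X,\Sigma)$ whenever $\Sigma$ fixes $X$.
\end{Not}

Observe that an element of $\hC$ which normalises a section $\Sigma$ must centralise it, since the commutators lie in $F\cap\Sigma=1$. This applies in particular to elements of $F$.

\begin{prop}\label{invarianttree}
The graph $T$ is a tree, on which $\Gamma$ acts and $F$ acts cocompactly.
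\begin{enumerate}[(i)]
\item For $\Sigma\in V_1$ we have $F_\Sigma=\Fix(\Sigma)$ and $E^1_\Sigma=F_\Sigma\times\Sigma$. In particular $F_\Sigma$ is finitely generated, and the image $H_\Sigma$ of $E_\Sigma$ in $\Out(F_\Sigma)$ is finite.
\item For an edge $e=(X,\Sigma)$, the group $F_e=F_X\cap F_\Sigma$ is finitely generated, and we have $E^1_X=F_X\Sigma$ and $E^1_e=F_e\times\Sigma$.
\item Each $L\in\cL$ fixes a vertex of $T$. If $L$ fixes $\Sigma\in V_1$ and $F_\Sigma$ is non-abelian, then either $L$ fixes a vertex in $V_0$, or $L$ has finite image in $\Aut(F_\Sigma)$.
\end{enumerate}
\end{prop}
\begin{proof}
The definition of $T$ is $\Gamma$-invariant. Items (i) and (ii) follow from the observation above, Theorem~\ref{fixed}, and the equality $E^1=F\Sigma$. To see that $T$ is a tree, we compare it with a refinement of $S$.

Each edge $e$ of $S$ gives a section $\Sigma_e=E^1_e$. Each surface vertex $y$ also gives a section $\Sigma_y$, namely the centraliser of $F_y$ in $E^1$. It fixes every edge at $y$. Both kinds of section consist of tame elements, by Lemma~\ref{tame}.

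Let $e$ be an edge of $S$ at a vertex with $F$-stabiliser $G$. We claim that $\Sigma_e$ fixes a vertex of $Y_G$ which belongs to $V_0$. This is clear if $G$ is cyclic. Otherwise $\Sigma_e$ fixes some vertex by Proposition~\ref{elliptic}. Suppose that this is a surface vertex $y$, so that $\Sigma_e\leq F_y\times\Sigma_y$. By Lemma~\ref{twistor} the projection of $\Sigma_e$ to $F_y$ is contained in $\cA$, and hence in a boundary subgroup. Then $\Sigma_e$ fixes the corresponding edge at $y$, and its other endpoint. This proves the claim.

We may therefore form an $E^1$-tree $R$ from $S$ by replacing each vertex $v$ with $Y_{F_v}$, and attaching the edges of $S$ equivariantly to vertices in $V_0$. Label each edge $e$ coming from $S$ by $\Sigma_e$, and each edge at a surface vertex $y$ by $\Sigma_y$. This labels every edge of $R$ by an element of $V_1$ which fixes it.

Suppose that a section $\Sigma$ fixes distinct vertices $X,X'\in V_0$. Then every edge of the segment $[X,X']$ in $R$ is labelled $\Sigma$. For an edge $e$ coming from $S$, we have $\Sigma\leq\Sigma_e$, and nested sections are equal. If the segment passes through a surface vertex $y$, then corresponding elements of $\Sigma$ and $\Sigma_y$ differ by an element of $F$ fixing two edges at $y$, and such an element is trivial.

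Consequently, for $\Sigma\in V_1$, the edges labelled $\Sigma$ form a subtree $R_\Sigma$, which contains exactly those elements of $V_0$ that are fixed by $\Sigma$. These subtrees cover the edges of $R$, and two of them can meet only in a vertex belonging to $V_0$. So their incidence graph $T$ is a tree. Each edge $(X,\Sigma)$ of $T$ comes from an edge of $R$ at $X$ labelled $\Sigma$, so $F$ acts cocompactly.

For (iii), Proposition~\ref{elliptic} with $G=F$ shows that $L\cap E^1$ fixes a vertex of $R$. If this is a surface vertex $y$, then $L\cap E^1$ normalises $\Sigma_y$. In either case $L\cap E^1$ fixes a vertex of $T$. It has finite index in $L$, so $L$ does too.

Finally, suppose that $L$ fixes $\Sigma$ and that $F_\Sigma$ is non-abelian, so that the elements of $\Sigma$ are tame. Let $A$ be the projection of $L\cap E^1\leq F_\Sigma\times\Sigma$ to $F_\Sigma$. It is normalised by $L$, and is contained in $\cA$ by Lemma~\ref{twistor}. If $A\neq1$ then it lies in a unique $F_X$, and $L$ fixes $X$. If $A=1$ then $L\cap E^1$ centralises $F_\Sigma$.
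\end{proof}

If $T$ is a point then $F=F_X$ for some $X$, and Theorem~\ref{mainthm} follows from Proposition~\ref{vertexgroups}(ii). So we assume that $T$ has an edge.

\subsection*{Characterising the Images of the Restriction Maps}

\begin{Not}\label{maps}
Let $D$ be the finite index subgroup of $C$ which preserves each $F$-orbit of edges of $T$, and acts trivially on $F_\Sigma$ whenever $\Sigma\in V_1$ has $F_\Sigma$ cyclic. For each vertex $v$ there is a homomorphism $D\to\Out(F_v)$, defined by restricting a representative which fixes $v$.
\begin{itemize}
\item Let $\rho\colon D\to\prod_{X\in V_0/F}\Out(F_X)$ be the product of these maps, and let $D_1=\ker\rho$.
\item Let $I$ be a set of representatives for the $E$-orbits of vertices $\Sigma\in V_1$ with $F_\Sigma$ non-abelian. Let $\mu\colon D_1\to\prod_{\Sigma\in I}\Out(F_\Sigma)$ be the product of the restriction maps, and let $D_2=\ker\mu$.
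\item For $\Sigma\in I$, put $\MC_\Sigma=\MC(F_\Sigma;\{F_e\};H_\Sigma)$, where $e$ ranges over representatives of the $F_\Sigma$-orbits of edges at $\Sigma$. This group is basic, by Proposition~\ref{invarianttree}.
\end{itemize}
\end{Not}

The image of $\rho$ is finitely generated and virtually abelian, by Proposition~\ref{vertexgroups}(ii). It remains to identify the image and kernel of $\mu$.

\begin{lem}\label{representatives}
Let $v$ be a vertex of $T$. If $\Psi\in D_1$ and $v\in V_0$, or if $\Psi\in D_2$ and $v$ is arbitrary, then $\Psi$ has a representative $\chi_v$ which centralises $E^1_v$. Moreover, $\mu(D_1)\leq\prod_{\Sigma\in I}\MC_\Sigma$.
\end{lem}
\begin{proof}
Let $\Psi\in D_1$ and $X\in V_0$. If $F_X$ is non-abelian, take a representative centralising $F_X$. Its commutator with any element of $E_X$ lies in $F$ and centralises $F_X$, so is trivial. If $F_X$ is cyclic, take a representative fixing an edge $(X,\Sigma)$. It centralises both $F_X$ and $\Sigma$, and $E^1_X=F_X\Sigma$.

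Let $\Psi\in D_2$ and $\Sigma\in V_1$. If $\Sigma\in I$ or $F_\Sigma$ is cyclic, then some representative fixes $\Sigma$ and centralises $F_\Sigma$, so it centralises $F_\Sigma\times\Sigma$. The remaining vertices are dealt with by conjugating by $E$, which preserves the outer class $\Psi$.

For the last statement, let $\Psi\in D_1$ and let $e=(X,\Sigma)$ be an edge. Then $\chi_X$ fixes $\Sigma$ and centralises $F_e$. Its commutator with an element of $E_\Sigma$ lies in $F_\Sigma$, so its restriction to $F_\Sigma$ commutes with $H_\Sigma$ as an outer automorphism.
\end{proof}

Preimages will come from the following lemma, which is the construction of \cite[Section 4]{AM} with $E$ in place of the mapping torus. We say that $\chi\in\Aut(F)$ \emph{acts as $g$} on a subgroup of $E$ if $g^{-1}\chi$ centralises that subgroup.

\begin{lem}\label{extension}
Let $\Sigma\in I$, and let $e_i=(X_i,\Sigma)$ represent the $E_\Sigma$-orbits of edges at $\Sigma$. Let $\theta$ be an automorphism of $E_\Sigma$ which preserves each coset of $F_\Sigma$, and agrees on each $E_{e_i}$ with conjugation by some $g_i\in F_\Sigma$. Then there is $\chi\in\Aut(F)$, whose outer class centralises $H$, such that:
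\begin{enumerate}[(i)]
\item conjugation by $\chi$ induces $\theta$ on $E_\Sigma$, and $\chi$ acts as $g_i$ on $E_{X_i}$;
\item if $v$ is a vertex outside the $E$-orbit of $\Sigma$, then $\chi$ acts as an element of $F$ on $E_v$, and for two adjacent such vertices the same element can be used.
\end{enumerate}
If the outer class of $\chi$ lies in $C$, then it lies in $D_1$.
\end{lem}
\begin{proof}
Write $E$ as the fundamental group of the quotient graph of groups for its action on $T$, based at $\Sigma$, with the $e_i$ as the edges leaving $\Sigma$. None of these is a loop. Define an automorphism $\hat\theta$ of the path group to be $\theta$ on $E_\Sigma$, to send the edge letter $e_i$ to $g_ie_i$, and to fix all other vertex groups and edge letters. The hypothesis on $g_i$ says exactly that the edge relations are preserved.

The homomorphism $E\to H$ extends to the path group, by sending the edges of a maximal tree to the identity. The extension is unchanged by precomposition with $\hat\theta$, as one sees on generators. So $\hat\theta$ restricts to an automorphism of $E$ preserving every coset of $F$. Let $\chi$ be its restriction to $F$. Applying $\hat\theta$ to $\eps(g)=\eps g\eps^{-1}$ shows that $\hat\theta(\eps)=\chi\eps\chi^{-1}$ for all $\eps\in E$. In particular the outer class of $\chi$ centralises $H$.

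A vertex $v$ outside the orbit of $\Sigma$ is represented by a path $p$ from the base point, and $E_v$ is the conjugate by $p$ of a vertex group fixed by $\hat\theta$. So $\chi$ acts on $E_v$ as $\hat\theta(p)p^{-1}$, which lies in $F$. This element equals $g_i$ when $p=e_i$, and is unchanged when $p$ is extended to an adjacent vertex outside the orbit of $\Sigma$. This gives (i) and (ii).

For the last statement, let $(X,\Sigma')$ be any edge. The group $E_X$ contains both $F_X$ and $\Sigma'$, and $\chi$ acts on it as an element of $F$. So $\chi$ preserves the $F$-orbit of this edge, and its outer class acts trivially on $F_X$. By (ii) it also acts trivially on $F_{\Sigma'}$ if that group is cyclic.
\end{proof}

\begin{prop}\label{finiteindex}
The image of $\mu$ has finite index in $\prod_{\Sigma\in I}\MC_\Sigma$.
\end{prop}
\begin{proof}
Fix $\Sigma\in I$. Write $\eps\mapsto\bar\eps$ for the map $E_\Sigma\to\Aut(F_\Sigma)$, and let $W$ be its image, which contains $F_\Sigma$ with finite index. Let $\cQ$ consist of the finite subgroups of $W$, together with the images of the groups $E_e$ for $e$ incident to $\Sigma$. These fall into finitely many $F_\Sigma$-conjugacy classes, and the image of $E_e$ contains $F_e$ as a normal subgroup of finite index. By Lemma~\ref{finiteorbit}, the group $N_\Sigma=\MC(F_\Sigma;\cQ;H_\Sigma)$ has finite index in $\MC_\Sigma$.

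Let $\psi$ represent an element of $N_\Sigma$. For $\eps\in E_\Sigma$ put
\[
c(\eps)=\psi\bar\eps\psi^{-1}\bar\eps^{-1}\in F_\Sigma,\qquad \theta(\eps)=c(\eps)\eps.
\]
Since $c$ is a cocycle, $\theta$ is a homomorphism. It induces $\psi$ on $F_\Sigma$ and the identity on $E_\Sigma/F_\Sigma$, so it is an automorphism. On any subgroup of $E_\Sigma$ whose image belongs to $\cQ$, it agrees with conjugation by an element of $F_\Sigma$. So Lemma~\ref{extension} applies, and produces an automorphism $\chi$.

We check that $\chi$ acts as an element of $F$ on each $L\in\cL$. Since $\chi$ commutes with $E$ modulo $F$, this property is unaffected by replacing $L$ with an $E$-conjugate. By Proposition~\ref{invarianttree}(iii), we may thus assume either that $L$ fixes a vertex outside the orbit of $\Sigma$, or that $L\leq E_\Sigma$ has finite image in $W$. The property holds in both cases.

Hence the outer class of $\chi$ lies in $C$, and so in $D_1$. Its image under $\mu$ is the class of $\psi$ in the coordinate $\Sigma$, and is trivial in the others. Therefore $\mu(D_1)$ contains $\prod_{\Sigma\in I}N_\Sigma$.
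\end{proof}

\begin{prop}\label{kernel}
There is a homomorphism $\nu$ from $D_2$ onto a finite product of finitely generated free groups, whose kernel is finitely generated and abelian.
\end{prop}
\begin{proof}
Orient the edges of $T$ from $V_1$ to $V_0$. Let $\cK$ be the group of families $(\chi_v)$ whose outer class lies in $D_2$ and for which $\chi_v$ centralises $E^1_v$. It maps onto $D_2$: choose $\chi_v$ by Lemma~\ref{representatives} for one vertex in each $F$-orbit, and extend equivariantly.

For an edge $e=(X,\Sigma)$, the element $z_e=\chi_\Sigma^{-1}\chi_X$ centralises $E^1_e=F_e\times\Sigma$. So it lies in the centraliser $Z_e$ of $F_e$ in $F_\Sigma$. In particular it commutes with $\chi'_\Sigma$ for every $\chi'\in\cK$. By Lemma~\ref{twists}, $\cK$ embeds in the product of the $Z_e$ over the finitely many $F$-orbits of edges.

Call $e$ \emph{free} if $F_e=1$ and $F_\Sigma$ is non-abelian. For all other edges $Z_e$ is cyclic. If $e$ is free then $\chi_\Sigma$ is determined by the outer class. So is $\chi_X$, because an element of $F$ centralising $E^1_X$ lies in both $F_X$ and $F_\Sigma$. Thus $z_e$ depends only on the outer class, and uniqueness gives $z_{\eps e}=\eps z_e\eps^{-1}$ for all $\eps\in E$. In particular $z_e\in\Fix(E_e)$.

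Choose representatives of the $E$-orbits of free edges, each incident to a vertex of $I$. The elements $z_e$ for these edges define a homomorphism
\[
\nu\colon D_2\longrightarrow\prod_e\Fix(E_e),
\]
and each $\Fix(E_e)$ is a finitely generated free group by Theorem~\ref{fixed}. A family representing an element of $\ker\nu$ has $z_e=1$ for every free edge. So $\ker\nu$ is a quotient of a subgroup of a finite product of cyclic groups.

To see that $\nu$ is onto, let $e=(X,\Sigma)$ be one of the chosen edges and let $z\in\Fix(E_e)\leq F_\Sigma$. Apply Lemma~\ref{extension} with $\theta$ the identity, including among the $e_i$ all the chosen edges at $\Sigma$. Take $g_i=z^{-1}$ for the edge $e$, and $g_i=1$ for the others. The resulting $\chi$ acts as an element of $F$ on every vertex stabiliser $E_v$, and hence on every $L\in\cL$. So its outer class lies in $D_2$. We have $\chi_\Sigma=\chi$ and $\chi_X=z\chi$, giving $z_e=z$. By parts (i) and (ii) of that lemma, the other coordinates are trivial.
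\end{proof}

We can now assemble the proof of the main theorem.

\centralisers*

\begin{proof}
We have already dealt with the cases where $\cA=\{1\}$ or $T$ is a point. Otherwise, let $C_0$ be a torsion free finite index subgroup of $D$ such that $\rho(C_0)\cong\Z^k$. Put $C_1=C_0\cap D_1$, $K=C_0\cap D_2$, $N=\mu(C_1)$ and $P=\nu(K)$. The groups $N$ and $P$ are as described, by Propositions~\ref{finiteindex} and~\ref{kernel}. The group $K\cap\ker\nu$ is finitely generated, abelian and torsion free. This gives the three exact sequences.

Type F is preserved by extensions and by passing to finite index subgroups, so $K$ has type F. By Theorem~\ref{mccool}, $N$ has a finite index subgroup of type F, and its preimage in $C_1$ has type F. Since $C_1$ is finitely generated, this preimage contains a finite index subgroup $C_1'$ which is characteristic in $C_1$, and so normal in $C_0$. The quotient $C_0/C_1'$ is finite-by-$\Z^k$, and hence contains $\Z^k$ with finite index. The preimage of this copy of $\Z^k$ has type F, and has finite index in $C$.
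\end{proof}

\autcentralisers*

\begin{proof}
For $L\leq\Aut(F)$ there is an exact sequence
\[
1\longrightarrow\Fix(L)\longrightarrow C_{\Aut(F)}(L)\longrightarrow\MC(F;\{L\};1)\longrightarrow1.
\]
The kernel is a finitely generated free group by Theorem~\ref{fixed}, and the quotient has type VF by Theorem~\ref{mainthm}.
\end{proof}

\end{document}
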